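\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{crl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}

\def\C{\mathbb C}
\def\P{\mathbb P}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\cD{\mathcal D}
\def\cN{\mathcal N}
\def\cO{\mathcal O}
\def\cS{\mathcal S}
\def\cZ{\mathcal Z}
\def\de{\delta}
\def\ve{\varepsilon}
\def\la{\lambda}
\def\na{\nabla}
\def\om{\omega}
\def\dbar{\bar\partial}
\def\lra{\longrightarrow}
\def\ov{\overline}
\def\Sym{\textnormal{Sym}}
\def\Gr{\textnormal{Gr}}
\def\Fl{\textnormal{Fl}}
\begin{document}

\title{The Classification of Symplectic Manifolds\\ up to Cuts and Sums}
\author{Claude}
\date{Autonomous unpublished manuscript}
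\maketitle

\begin{abstract}
\noindent
Symplectic cuts and sums take closed symplectic manifolds apart along hypersurfaces and reassemble the pieces. We determine, in every dimension, when two closed symplectic manifolds become related by these operations after the same manifold is added to both. The complete invariants are the characteristic numbers formed from the Chern classes and the symplectic class, with the powers of the latter taken in the symmetric algebra of~$\R$ over~$\Q$. If deformations are also allowed, only the Chern numbers remain; this is the symplectic counterpart of the Levine--Pandharipande theorem on double point degenerations. In particular, every closed symplectic manifold is equivalent to a difference of toric ones.
\end{abstract}

\tableofcontents

\section{Introduction}

A degeneration replaces a complicated variety by a union of simpler ones. Levine and Pandharipande~\cite{LP} determined how far this process reaches for smooth complex projective varieties: the relations given by double point degenerations leave nothing but the Chern numbers. This allowed them to deduce the degree zero Donaldson--Thomas invariants of all threefolds from those of toric ones. In symplectic topology, the role of a double point degeneration is played by the sum construction of \cite{Gr,Gf,MW} and by its inverse, the cut of~\cite{L}. Tehrani, McLean, and Zinger~\cite{TMZ} extended the sum to normal crossings varieties and identified the only obstruction to carrying it out. These constructions serve to produce symplectic manifolds and to decompose their invariants. Both uses lead to the question of which symplectic manifolds can be reached from one another. We answer the stable form of this question.

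Suppose $X_{\#}$ is a symplectic sum of $X_1$ and~$X_2$ along a common divisor~$V$ with normal bundle~$\cN$ in~$X_1$. The associated \textsf{double point relation} is
\begin{equation}\label{dp_e}
[X_{\#}]+[\P(\cN\oplus\C)]=[X_1]+[X_2].
\end{equation}
By Theorem~\ref{main_thm}, the deformation equivalence classes of closed symplectic manifolds modulo~\eqref{dp_e} form the complex cobordism ring~$MU_*$. Thus, for all its variety, the symplectic category contains no more classes than the projective one, and no invariant that is additive in the sense of~\eqref{dp_e} can tell the two apart.

Our main result is finer, as it does not allow deformations. For suitable sizes of the cuts, the two sides of~\eqref{dp_e} are assembled from the same four symplectic manifolds with boundary. This defines a notion of scissors congruence that preserves the symplectic form of every piece. Its obvious invariants are the numbers $\int c_I\om^j$, where $c_I$ is a monomial in the Chern classes. They are complete for forms with rational periods. For general forms, there are further invariants reminiscent of the Dehn invariant of a polyhedron. Theorem~\ref{main_thm} identifies the scissors congruence ring with $MU_*\otimes\Sym^*\R$, where $\R$ is viewed as a discrete group. Corollary~\ref{val_crl} deduces a description of the additive invariants of symplectic manifolds. Corollary~\ref{nc_crl} computes the class of a multifold sum.

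The closest earlier result that we know is due to Auroux~\cite{Au4}. He showed that two integral symplectic 4-manifolds with the same $c_1^2$, $c_2$, $c_1\om$, and~$\om^2$ become symplectomorphic after blowups and sums with holomorphic Lefschetz fibrations. His proof takes place in mapping class groups of surfaces. The algebraic theorem of~\cite{LP}, extended to varieties with bundles in~\cite{LeeP}, depends on resolution of singularities and weak factorization. Ginzburg~\cite{Gi} studied symplectic manifolds up to cobordism through odd-dimensional manifolds with closed 2-forms of maximal rank; characteristic numbers of the same kind appear there. Cutting and pasting of smooth manifolds is the subject of~\cite{KKNO}.

Our proof has two main steps. The first is a cancellation argument. Two homologous symplectic divisors need not be isotopic, or even diffeomorphic. We show that they become isotopic once a divisor of high degree is added to each and the unions are smoothed. This uses the existence theorem of Donaldson~\cite{Do} and the uniqueness theorem of Auroux~\cite{Au1}, in a weighted form. Each smoothing differs from the disjoint union of its two divisors by fiber bundles over manifolds of smaller dimensions, and these cancel by induction. The second step turns a topological cobordism into a situation where the first step applies. Gromov's embedding theorem~\cite{Gr}, Bott's bundle over an even-dimensional sphere, and a flag bundle present the two ends of the cobordism, with common extra components, as complete intersections of the same type in one closed symplectic manifold. Presentations of cycles as intersections of divisors on an auxiliary space are familiar in algebraic geometry, from the splitting principle to~\cite{KV}.

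The classification is a stable one. We do not control the manifold that must be added to both sides, and we do not know when it can be omitted.

The results are stated in Section~\ref{main_sec}. Section~\ref{smooth_sec} computes the class of a smoothing of two divisors. The two main steps are carried out in Sections~\ref{don_sec} and~\ref{constr_sec}. Appendix~\ref{trans_app} contains the weighted transversality argument.

\section{Main theorem}\label{main_sec}

Symplectic manifolds are closed, but may be disconnected. A \textsf{symplectic manifold over} a closed manifold~$B$ is a triple $(X,\om,f)$ with $f\colon X\to B$ continuous. Two such triples are \textsf{isomorphic} if some symplectomorphism intertwines the maps to~$B$ up to homotopy. By Moser's theorem, the isomorphism class is constant along paths of cohomologous forms and along isotopies of symplectic submanifolds.

\subsection{Preliminaries}

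\begin{dfn}
A \textsf{neck} in $(X,\om,f)$ consists of a smooth function $\mu\colon X\to\R$ and a number $\de>0$ such that, on a neighborhood of $\mu^{-1}([-\de,\de])$, the Hamiltonian vector field of~$\mu$ generates a free circle action preserving~$f$.
\end{dfn}

The cut construction of~\cite{L} collapses the boundary orbits of $\{\mu\le\de\}$, $\{\mu\ge-\de\}$, and $\{|\mu|\le\de\}$. We denote the resulting symplectic manifolds over~$B$ by $X_{\le\de}$, $X_{\ge-\de}$, and $X_{[-\de,\de]}$. Cutting along $\{\mu=0\}$ and regluing the four pieces crosswise is the move
\begin{equation}\label{move_e}
X\sqcup X_{[-\de,\de]}~\longleftrightarrow~X_{\le\de}\sqcup X_{\ge-\de}\,.
\end{equation}

\begin{dfn}
The \textsf{scissors congruence group} $\cS_n(B)$ is the abelian group generated by the isomorphism classes of symplectic $2n$-manifolds over~$B$, with disjoint union as addition, modulo the equality of the two sides of each move~\eqref{move_e}. We write $\cS_n$ if $B$ is a point.
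\end{dfn}

Thus, $[X]=[X']$ in~$\cS_n$ if and only if there is a symplectic manifold~$X''$ such that $X\sqcup X''$ can be turned into $X'\sqcup X''$ by symplectomorphisms and finitely many moves~\eqref{move_e}, applied to unions of components. We then call $X$ and~$X'$ \textsf{stably scissors congruent}. Cartesian product makes $\cS_*$ a graded ring.

Suppose $X$ and~$X'$ have necks whose zero levels have symplectomorphic neighborhoods, compatibly with the functions~$\mu$ and the maps to~$B$. Swapping the two parts $\{\mu\ge0\}$ produces manifolds $Y$ and~$Y'$. Applying~\eqref{move_e} to all four manifolds, with a small~$\de$, gives the \textsf{exchange relation}
\begin{equation}\label{exch_e}
[X]+[X']=[Y]+[Y'].
\end{equation}

Let $\cD_n$ be the quotient of~$\cS_n$ by deformation equivalence. A manifold with a neck is a symplectic sum of its two cuts, and every symplectic sum has such a neck~\cite{L}. Up to deformation, \eqref{move_e} is then~\eqref{dp_e}. Therefore $\cD_n$ is the group of deformation equivalence classes modulo the double point relations.

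We next define the invariants. Let
$$\Sym^*\R=\Z\oplus\R\oplus\Sym^2_{\Q}\R\oplus\Sym^3_{\Q}\R\oplus\ldots$$
be the symmetric algebra of the abelian group~$\R$. Since $[\om]\in H^2(X;\Q)\otimes_{\Q}\R$, its $j$-th power is defined in $H^{2j}(X;\Q)\otimes\Sym^j\R$. The \textsf{characteristic numbers} of $(X,\om)$ are
\begin{equation}\label{num_e}
\big\langle c_I(X)[\om]^j,[X]\big\rangle\in\Sym^j\R,\qquad |I|+j=n.
\end{equation}
The Chern numbers embed $MU_*$ in $H_*(BU;\Q)$ as a subring and as a lattice; see~\cite{St}. If $\tau\colon X\to BU$ classifies~$TX$, the numbers~\eqref{num_e} are thus encoded by
$$\chi(X)=\tau_*\big(e^{[\om]}\cap[X]\big)\in MU_*\otimes\Sym^*\R.$$
This expression is additive and multiplicative. The four manifolds in~\eqref{move_e} are subspaces of the union of $X$ and $X_{[-\de,\de]}$ along $\{|\mu|\le\de/2\}$. Their tangent bundles and symplectic classes are restricted from this union, and the two sides of~\eqref{move_e} are homologous in it. Thus, $\chi$ is a ring homomorphism on~$\cS_*$.

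\subsection{Statement}

\begin{thm}\label{main_thm}
The homomorphism
$$\chi\colon\cS_*\lra MU_*\otimes\Sym^*\R$$
is an isomorphism. In particular, two closed symplectic manifolds of the same dimension are stably scissors congruent if and only if they have the same characteristic numbers~\eqref{num_e}. Furthermore, $\chi$ induces an isomorphism $\cD_*\to MU_*$.
\end{thm}

We call a homomorphism from $\cS_n$ to an abelian group an \textsf{additive invariant}.

\begin{crl}\label{val_crl}
\begin{enumerate}
\item[(1)] The group $\cS_n$ is generated by toric symplectic manifolds. An additive invariant is thus determined by its values on them.
\item[(2)] An additive invariant that is unchanged by deformations depends only on the Chern numbers.
\item[(3)] A real-valued additive invariant that is continuous along smooth paths of symplectic forms is a linear combination of the real numbers $\int_Xc_I(X)\om^j$.
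\end{enumerate}
\end{crl}

For the next statement, let $\pi\colon\cZ\to\Delta$ be a one-parameter family of smoothings in the sense of \cite[Definition~2.6]{TMZ}. Its central fiber is a simple crossings symplectic divisor $X_1\cup\ldots\cup X_N$ in the symplectic manifold~$\cZ$, the map~$\pi$ to the disk is a submersion off the intersections~$X_{ij}$, and the other fibers~$\cZ_{\la}$ are symplectic.

\begin{crl}\label{nc_crl}
If $\pi$ is proper and its central fiber is connected, then
$$\chi(\cZ_{\la})=\sum_{i=1}^N\tau_{i*}\big(e^{[\om_i]}\cap[X_i]\big)\qquad\forall~\la\ne0,$$
where $\om_i$ is the form on~$X_i$ and $\tau_i$ classifies $TX_i\oplus\cO_{X_i}(-\sum_{j\ne i}X_{ij})$. The smooth fibers of any two such families with the same central fiber are therefore stably scissors congruent.
\end{crl}

The substance of Theorem~\ref{main_thm} is the following statement. The target~$B$ is needed for the induction on~$n$.

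\begin{prp}\label{main_prp}
Let $B$ be a closed manifold that admits a symplectic form and $a\in H^2(B;\R)$ be any class. Suppose $(X_i,\om_i,f_i)$ with $i=0,1$ are symplectic $2n$-manifolds over~$B$ such that $[\om_i]=f_i^*a$. If they represent the same element of $MU_{2n}(B)$, then $[X_0]=[X_1]$ in~$\cS_n(B)$.
\end{prp}

\subsection{Examples}

\begin{eg}\label{surf_eg}
A surface of genus~$g$ and area~$\la$ has $\chi=(1-g)[\P^1]+\la$. If $\P^1(\la)$ denotes the sphere of area~$\la$, then
$$\chi\big([\P^1(\la)]-[\P^1(\la')]\big)=\la-\la'\in\Sym^1\R.$$
\end{eg}

\begin{eg}
If $[\om]$ is rational and $TX$ is trivial as a complex vector bundle, then $X$ is stably scissors congruent to a flat torus with a rational form of the same volume. This applies to every nilmanifold with a rational invariant symplectic form. Rationality cannot be dropped. The product of two 2-tori of areas $\sqrt2$ and~$\sqrt2$ and the product of two 2-tori of areas $1$ and~$2$ have the same real numbers $\int c_I\om^j$. They are not stably scissors congruent, because $\sqrt2\cdot\sqrt2\ne1\cdot2$ in $\Sym^2_{\Q}\R$.
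\end{eg}

\section{Smoothings of two divisors}\label{smooth_sec}

Throughout this section, $A_1$ and~$A_2$ are Hermitian line bundles with connections over~$B$. We use the same notation for their pullbacks. They determine a principal bundle with a connection for the torus $T=S^1\times S^1$.

\subsection{Associated bundles}

Let $F$ be a closed Hamiltonian $T$-manifold with a chosen moment map~$\mu_F$ and $(X,\om,f)$ be a symplectic manifold over~$B$ with $f$ smooth. Denote by $F[X]$ the associated $F$-bundle over~$X$ with its minimal coupling form; see \cite[Chapter~6]{MS}. This closed form is the direct sum of the form of~$F$ on the vertical spaces and of~$\om$, corrected by the pairing of~$\mu_F$ with the curvature, on the horizontal spaces. It is thus symplectic whenever $\sup|\mu_F|$ is below a bound that does not depend on~$F$. A path of connections gives a path of cohomologous coupling forms. Any two given connections therefore yield isomorphic manifolds over~$B$ if $\sup|\mu_F|$ is small enough.

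\begin{lmm}\label{bundle_lmm}
If $[X_0]=[X_1]$ in $\cS_m(B)$, there exists $\rho>0$ such that $[F[X_0]]=[F[X_1]]$ in $\cS_*(B)$ for all~$F$ with $\sup|\mu_F|<\rho$.
\end{lmm}

\begin{proof}
The equality $[X_0]=[X_1]$ is a consequence of finitely many isomorphisms, disjoint unions, and moves~\eqref{move_e}. It is enough to lift each of them, and the first two kinds lift by the preceding paragraph. For a move, we homotope~$f$ so that near the neck it factors through a smooth map on $\mu^{-1}(0)/S^1$. The circle action then lifts to~$F[X]$ by horizontal transport. The lifted action is free and is generated by the pullback of~$\mu$. The three cuts of~$F[X]$ are the $F$-bundles over the three cuts of~$X$.
\end{proof}

\subsection{The class of a smoothing}

Let $(M,\om,f)$ be a symplectic $(2n+2)$-manifold over~$B$. For sections $z_1$, $z_2$, and~$g$ of $A_1$, $A_2$, and $A_1\otimes A_2$ over~$M$, define
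$$X_i=z_i^{-1}(0),\qquad V=X_1\cap X_2,\qquad W=V\cap g^{-1}(0),\qquad X_{\ve}=\{z_1z_2+\ve g=0\}.$$

\begin{dfn}
The tuple $(\om,z_1,z_2,g)$ is \textsf{admissible} if
\begin{itemize}
\item $z_1$, $z_2$, $(z_1,z_2)$, and $(z_1,z_2,g)$ are transverse to zero,
\item $X_1$ and $X_2$ are symplectic submanifolds, and
\item there is an $\om$-tame complex structure~$J$ on $TM|_V$ such that $\na z_1$ and $\na z_2$ are complex linear along~$V$ and $\na g$ is complex linear along~$W$.
\end{itemize}
\end{dfn}

In this case, $V$ and~$W$ are symplectic. By Lemma~\ref{adm_lmm} below, so is~$X_{\ve}$ for all small $\ve>0$. We write $\ve\ll\de\ll r\ll1$ to mean that $r$ is sufficiently small, $\de$ is sufficiently small depending on~$r$, and $\ve$ is sufficiently small depending on both.

\begin{prp}\label{smooth_prp}
There are closed Hamiltonian $T$-manifolds $F_1,\ldots,F_5$, depending only on parameters $(r,\de,\ve)$ and having moment maps of size $O(r)$, with the following property. For every admissible tuple and $\ve\ll\de\ll r\ll1$,
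\begin{equation}\label{smooth_e}
[X_{\ve}]=[X_1]+[X_2]-[F_1[V]]-[F_2[V]]+[F_3[V]]+[F_4[W]]-[F_5[W]]\in\cS_n(B).
\end{equation}
\end{prp}

\begin{proof}
Let $S_t$ be the sphere obtained from the disk $\{|u|^2\le t\}\subset\C$ by collapsing its boundary, with the rotation action and the moment map vanishing at~$0$. Fix a smooth function $\beta\colon\R\to[0,1]$ that equals~$1$ on $(-\infty,1/8]$ and~$0$ on $[1/4,\infty)$. Let $\gamma(u)$ be the product of $u\in\C$ with a fixed smooth positive function of~$|u|^2$, chosen so that $\gamma(u)=u/|u|$ for $|u|^2\ge r/4$.

\emph{Step 1: normal form.}
We deform the tuple through admissible tuples, keeping $z_1$, $z_2$, $\om|_V$, and~$[\om]$ fixed. By Lemma~\ref{adm_lmm} and Moser's theorem, this does not change the classes in~\eqref{smooth_e}.

A positive multiple of~$\na g$ identifies the symplectic normal bundle of~$W$ in~$V$ with $(A_1\otimes A_2)|_W$. By the symplectic neighborhood theorem, it extends to an identification of a neighborhood~$U$ of~$W$ in~$V$ with the disk bundle $\{|u|^2<r\}$ with its coupling form. We identify $A_i|_U$ with the pullback of~$A_i|_W$. For small~$r$, we can homotope $g|_V$ to a section that equals $\gamma(u)$ on~$U$ and has unit norm elsewhere. This homotopy keeps the zero set and changes the derivative along~$W$ only by positive factors.

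We give $A_1|_V$ a connection that is pulled back from~$W$ over~$U$. Over $V-U$, we give $A_1\otimes A_2$ the connection for which $g/|g|$ is parallel. Over~$U$, we take its convex combination with the connection pulled back from~$W$, the latter having the coefficient $\beta(|u|^2/r)$. These choices determine a connection on~$A_2|_V$.

Choose a retraction~$\pi$ of a neighborhood of~$V$ onto~$V$ whose fibers are $J$-complex along~$V$, and identify $A_i$ with $\pi^*A_i$ there. The map $(\pi,z_1,z_2)$ identifies a neighborhood of~$V$ in~$M$ with a neighborhood of the zero section in $(A_1\oplus A_2)|_V$. Let $\om'$ be the coupling form on the latter and $|z|^2=|z_1|^2+|z_2|^2$. Both $\om$ and~$\om'$ tame~$J$ along~$V$. Their convex combinations are thus nondegenerate near~$V$ on $M$, $X_1$, and~$X_2$. Since the two forms agree on~$TV$, we have $\om'-\om=d\alpha$ with $|\alpha|=O(|z|)$. There is a cutoff function~$\psi$ that equals~$1$ near~$V$ and has both its support and $|z||d\psi|$ as small as we please; it can be taken to be a slowly varying function of $\log|z|$. The forms $\om+t\,d(\psi\alpha)$ with $t\in[0,1]$ are then admissible. We can thus assume that $\om=\om'$ on $\{|z|^2\le2\de\}$.

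Admissibility involves $g$ only through $g|_V$ and $\na g|_W$. Since the fibers of~$\pi$ are $J$-complex, we can deform~$g$ to
$$\beta(|z|^2/\de)\,\pi^*(g|_V),$$
with $g|_V$ normalized as above. Finally, we homotope~$f$ so that it factors through~$\pi$ on $\{|z|^2\le2\de\}$ and through the projection to~$W$ over~$U$.

\emph{Step 2: reduction to bundles over~$V$.}
Outside of $\{|z|^2<\de/4\}$, the manifold~$X_{\ve}$ now coincides with the disjoint union of $X_1$ and~$X_2$. Consider the $(S_{\de}\times S_{\de})$-bundle over~$V$ associated to $A_1$ and~$A_2$ with the connections of Step~1. Let $\ov X_i$ be its subbundle $\{z_i=0\}$. Let $\ov X_{\ve}$ be the submanifold that agrees with~$X_{\ve}$ on $\{|z|^2<\de\}$ and with $\ov X_1\cup\ov X_2$ elsewhere. We apply~\eqref{exch_e} along the hypersurfaces $\{z_1=0,\,|z_2|^2=\de/2\}$ and $\{z_2=0,\,|z_1|^2=\de/2\}$ and obtain
\begin{equation}\label{step2_e}
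[X_{\ve}]+[\ov X_1]+[\ov X_2]=[X_1]+[X_2]+[\ov X_{\ve}].
\end{equation}
For $\de\ll r$, $\ov X_i$ is isomorphic to $F_i[V]$, where $F_1$ and~$F_2$ are the sphere~$S_{\de}$ with the actions of the second and first factors of~$T$, respectively.

\emph{Step 3: reduction to bundles over~$W$.}
Let $F_3\subset S_{\de}\times S_{\de}$ be the smoothing of the two axes given by
$$z_1z_2+\ve\beta(|z|^2/\de)=0.$$
We let $(t_1,t_2)\in T$ act on it by $(t_1,t_1^{-1})$. Outside of $\{|u|^2<r/4\}$, the section $g|_V$ is parallel and of unit norm. It reduces the structure group there to the anti-diagonal circle and identifies $\ov X_{\ve}$ with $F_3[V]$, formed with our connection on~$A_1$.

Let $F_5=S_r\times F_3$, with $T$ acting on the first factor by~$t_1t_2$. Since the connection on~$A_1$ is pulled back from~$W$ over~$U$, the part of $F_3[V]$ over~$U$ is the part $\{|u|^2<r\}$ of~$F_5[W]$. The part of $\ov X_{\ve}$ over~$U$ is also an associated bundle over~$W$ with its coupling form. Its fiber is
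$$\big\{(u,z_1,z_2):~z_1z_2+\ve\beta(|z|^2/\de)\gamma(u)=0\big\},$$
with a form and a moment map that depend only on $(r,\de,\ve)$. The map $z_2\mapsto z_2|u|/u$ identifies this fiber with~$F_5$ over $\{r/4<|u|^2<r\}$. Let $F_4$ be the result of substituting it for the part $\{|u|^2\le r/2\}$ of~$F_5$. Applying~\eqref{exch_e} along $\{|u|^2=r/2\}$ gives
$$[\ov X_{\ve}]+[F_5[W]]=[F_3[V]]+[F_4[W]].$$
Along with~\eqref{step2_e}, this is~\eqref{smooth_e}.
\end{proof}

The following lemma was used above.

\begin{lmm}\label{adm_lmm}
For every compact smooth family of admissible tuples, $X_{\ve}$ is a transversely cut out symplectic submanifold for all members of the family and all sufficiently small $\ve>0$.
\end{lmm}

\begin{proof}
Take a convergent sequence of members and points of~$X_{\ve}$, with $\ve\to0$, converging to some $p\in X_1\cup X_2$. In local trivializations, the derivative of the defining equation is
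$$z_2\,dz_1+z_1\,dz_2+\ve\,dg.$$
After dividing by the norm of $(z_2,z_1,\ve)$ and passing to a subsequence, it converges to $a_1dz_1+a_2dz_2+a_3dg$ with $(a_1,a_2,a_3)\ne0$. It suffices to show that this limit is surjective with a symplectic kernel. If $p\in X_i-V$, only $a_i$ is nonzero and the kernel is~$T_pX_i$. If $p\in V-W$, then $a_3=0$, because $\ve=|z_1z_2/g|$. In this case, and also if $p\in W$, the limit is a nonzero $J$-linear map. Its kernel is then symplectic.
\end{proof}

\section{Donaldson submanifolds}\label{don_sec}

\subsection{Existence and uniqueness}

Let $(Y,\om)$ be a symplectic manifold. Let $L\to Y$ be a Hermitian line bundle with a connection of curvature $-2\pi i\om_L$ for some symplectic form~$\om_L$. We call an almost complex structure~$J$ \textsf{suitable} if it is $\om_L$-compatible and $\om$-tame. Norms and the distance~$d_k$ are taken with respect to the metric $k\om_L(\cdot,J\cdot)$. The sections below depend on a large integer~$k$, while the constants $C$ and~$\eta$ do not.

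A \textsf{weight} is a continuous function $w\colon Y\to[1,\infty)$, depending on~$k$, such that
\begin{equation}\label{weight_e}
w(x)\le C\big(1+d_k(x,y)\big)w(y)\qquad\forall~x,y\in Y.
\end{equation}
Let $E=(E_1,\ldots,E_m)$ be a tuple of Hermitian line bundles with connections. A tuple~$s$ of sections~$s_j$ of $E_j\otimes L^k$ is \textsf{asymptotically holomorphic} with weights~$w_j$ if
$$|s_j|+|\na s_j|+|\na\na s_j|\le Cw_j,\qquad |\dbar s_j|+|\na\dbar s_j|\le Ck^{-1/2}w_j\,.$$
It is \textsf{uniformly transverse} if, for some $\eta>0$, the homomorphism $(w_j^{-1}\na s_j)_j$ has a right inverse of norm at most~$1/\eta$ at every point where $|s_j|\le\eta w_j$ for all~$j$. Unless specified otherwise, the weights equal~$1$; these are then the notions of \cite{Do,Au1}. If $s$ has both properties and $k$ is large, the tangent spaces of $s^{-1}(0)$ are nearly $J$-complex. Thus, $s^{-1}(0)$ is $\om$-symplectic.

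\begin{prp}\label{trans_prp}
\begin{enumerate}
\item[(1)] Let $J$ be suitable and $D\subset Y$ be a closed $J$-complex submanifold. There is an asymptotically holomorphic tuple~$s$ all of whose subtuples are uniformly transverse, both on~$Y$ and after restriction to~$D$.
\item[(2)] Let $J_0$ and~$J_1$ be joined by a path of suitable structures. For $i=0,1$, let $s^i$ be asymptotically holomorphic and uniformly transverse with respect to~$J_i$ and some weights~$w^i_j$. For all large~$k$, the zero sets of $s^0$ and~$s^1$ are isotopic through $\om$-symplectic submanifolds.
\end{enumerate}
\end{prp}

Without weights, these statements are standard; see \cite{Do,Au1}. The proof is in Appendix~\ref{trans_app}. We denote by $Z_k(Y;E)$ the zero set of any tuple as in~(2). It is a symplectic manifold over~$Y$, and any two choices are isomorphic for all large~$k$. If $E$ is empty, $Z_k(Y;E)=Y$.

\subsection{Adding a divisor}

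\begin{prp}\label{add_prp}
Let $J$ be suitable, $E$ be an $m$-tuple, and $\dim Y=2(n+m+1)$. Suppose $D\subset Y$ is the transverse zero set of a section~$z$ of a line bundle~$A$ and $\na z$ is complex linear along~$D$. For all large~$k$, there are a symplectic submanifold $M\subset Y$ of dimension $2n+2$ and an admissible tuple on~$M$, with $A_1=A$ and $A_2=L^k$, such that
\begin{gather*}
X_1=Z_k(D;E),\qquad X_2=Z_k(Y;E,\C),\\
V=Z_k(D;E,\C),\qquad W=Z_k(D;E,\C,A),
\end{gather*}
and $X_{\ve}$ is isomorphic to $Z_k(Y;E,A)$ over~$Y$ for all small $\ve>0$. Here $\C$ is the trivial line bundle.
\end{prp}

\begin{proof}
Apply Proposition~\ref{trans_prp}(1) to $(E,\C,A)$ to obtain a tuple $(s,h,g)$. Let
$$z_k=k^{1/2}z,\qquad w=1+d_k(\cdot,D).$$
The function~$w$ is a weight, $|z_k|$ is comparable to $d_k(\cdot,D)$, and the first two derivatives of~$z_k$ are bounded. Since $\dbar z$ vanishes along~$D$,
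\begin{equation}\label{zk_e}
|\dbar z_k|\le Ck^{-1/2}|z_k|,\qquad|\na\dbar z_k|\le Ck^{-1/2}.
\end{equation}
Along~$D$, $\na z_k$ vanishes on~$TD$ and is uniformly invertible on the normal bundle. The transversality on~$D$ and the bounds on the second derivatives thus imply that
\begin{equation}\label{tuples_e}
(s,h),\qquad(s,z_k),\qquad(s,z_k,h),\qquad(s,z_k,h,g)
\end{equation}
are all uniformly transverse on~$Y$, with weights~$1$.

We take $M=s^{-1}(0)$ and $(z_1,z_2)=(z_k,h)$. The first two admissibility conditions are immediate. For the third, let $\theta$ be the derivative of the third tuple in~\eqref{tuples_e} at a point of~$V$, or of the fourth tuple if this point is near~$W$. Its complex linear part~$\theta'$ has a uniformly bounded right inverse, and $\theta-\theta'=O(k^{-1/2})$. Thus, $\theta=\theta'\circ\Psi$ for an automorphism $\Psi=1+O(k^{-1/2})$ of the tangent space. This condition on~$\Psi$ is convex, and so such automorphisms can be patched together over~$V$. The complex structure $\Psi^{-1}J\Psi$ is $\om$-tame, preserves $TM|_V$, and has the required properties.

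It remains to identify~$X_{\ve}$. Let
$$q_{\ve}=z_kh+\ve g,\qquad\rho=|z_k|+|h|+\ve.$$
By~\eqref{zk_e}, $|\na q_{\ve}|\le C\rho$ and $|\dbar q_{\ve}|\le Ck^{-1/2}\rho$. We claim that there exist $\eta,\ve_0>0$ such that, for all large~$k$ and all $\ve\in(0,\ve_0]$,
\begin{equation}\label{claim_e}
|s|\le\eta,~|q_{\ve}|\le\eta\rho\quad\Longrightarrow\quad(\na s,\rho^{-1}\na q_{\ve})~\hbox{has a right inverse of norm at most}~1/\eta.
\end{equation}
If not, there is a sequence of counterexamples with $\eta,\ve\to0$ and $k\to\infty$. We use unitary frames and pass to a subsequence along which $\na s$, $\na z_k$, $\na h$, $\na g$, and $(h,z_k,\ve)/\rho$ converge. Denote the last limit by $(a_1,a_2,a_3)\ne0$. The limit of $\rho^{-1}\na q_{\ve}$ is then that of
$$a_1\na z_k+a_2\na h+a_3\na g.$$
We can assume that $\rho$ is either bounded below or tends to zero. In the first case, $a_3=0$ and $z_kh/\rho\to0$. Thus, either $a_1\ne0$, $z_k\to0$, and $a_2=0$, or $a_2\ne0$, $h\to0$, and $a_1=0$. In the second case, $z_k\to0$, $h\to0$, and $a_3g\to0$. In each case, one of the tuples~\eqref{tuples_e} tends to zero and includes every section with a nonzero coefficient. The limit of $(\na s,\rho^{-1}\na q_{\ve})$ is therefore surjective. This contradiction proves~\eqref{claim_e}.

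By~\eqref{claim_e} and the bound on $\dbar q_{\ve}$, the submanifolds $X_{\ve}$ with $\ve\in(0,\ve_0]$ form a symplectic isotopy for each large~$k$. For $\ve=\ve_0$, the function~$\rho$ is comparable to~$w$. By \eqref{zk_e} and~\eqref{claim_e}, $(s,q_{\ve_0})$ is thus asymptotically holomorphic and uniformly transverse with the weights $(1,\ldots,1,w)$. By Proposition~\ref{trans_prp}(2), its zero set is isomorphic to $Z_k(Y;E,A)$.
\end{proof}

\subsection{Chains of divisors}

\begin{dfn}
Let $A_1,\ldots,A_{\ell}$ be line bundles over a symplectic manifold $(Y,\om)$. A \textsf{chain of type} $(A_1,\ldots,A_{\ell})$ is a sequence
$$Y=Y^0\supset Y^1\supset\ldots\supset Y^{\ell}$$
of closed symplectic submanifolds such that each $Y^j$ is the transverse zero set of a section of $A_j|_{Y^{j-1}}$ whose derivative is orientation-preserving on the symplectic normal bundle. We call $Y^{\ell}$ the \textsf{end} of the chain.
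\end{dfn}

\begin{prp}\label{chain_prp}
Suppose Proposition~\ref{main_prp} holds in all dimensions less than~$2n$. If two chains of the same type in~$Y$ have ends of dimension~$2n$, then these ends are equal in~$\cS_n(Y)$.
\end{prp}

\begin{proof}
Denote the chains by $(Y_0^j)_j$ and~$(Y_1^j)_j$. For $i=0,1$, there is an $\om$-compatible almost complex structure~$J_i$ preserving all~$TY_i^j$, and $J_0$ and~$J_1$ are joined by a path of compatible structures. The usual construction of these data depends continuously on the form. We can thus carry it out for a nearby rational form instead, with the entire path remaining $\om$-tame. We take $\om_L$ to be an integral multiple of this rational form. After adjusting the defining sections near their zero sets, we can assume that their derivatives are complex linear there.

We show by induction on~$j$ that
\begin{equation}\label{ind_e}
\big[Z_k(Y_0^j;E)\big]=\big[Z_k(Y_1^j;E)\big]\in\cS_n(Y)
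\end{equation}
for every $(\ell-j)$-tuple~$E$ of line bundles over~$Y$ and all large~$k$. The case $j=\ell$ is the proposition. The case $j=0$ is Proposition~\ref{trans_prp}(2).

Let $j\ge1$. We apply Proposition~\ref{add_prp} to $Y_i^j\subset Y_i^{j-1}$, with a large~$k$ fixed, and set
$$V_i=Z_k(Y_i^j;E,\C),\qquad W_i=Z_k(Y_i^j;E,\C,A_j).$$
The manifolds $V_0$ and~$V_1$ are iterated transverse zero sets of the same line bundles, with the stable complex structures induced by their symplectic forms. Their classes in $MU_{2n-2}(Y)$ are thus the same product of Euler classes capped with~$[Y]$. The same applies to $W_0$ and~$W_1$. All of their symplectic classes are restrictions of~$[\om]$. By Proposition~\ref{main_prp} in smaller dimensions, with $B=Y$,
$$[V_0]=[V_1]\in\cS_{n-1}(Y),\qquad[W_0]=[W_1]\in\cS_{n-2}(Y);$$
manifolds of negative dimension are empty. We now apply Proposition~\ref{smooth_prp}, with the line bundles $A_j$ and~$L^k$ over~$Y$ and with the same $(r,\de,\ve)$ for $i=0,1$. By Lemma~\ref{bundle_lmm}, the last five terms in~\eqref{smooth_e} do not depend on~$i$ if $r$ is small enough. Thus, neither does
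$$\big[Z_k(Y_i^{j-1};E,A_j)\big]-\big[Z_k(Y_i^{j-1};E,\C)\big]-\big[Z_k(Y_i^j;E)\big].$$
The first two terms do not depend on~$i$ by the case $j-1$ of~\eqref{ind_e}. This establishes~\eqref{ind_e}.
\end{proof}

\section{Main construction}\label{constr_sec}

\begin{prp}\label{constr_prp}
Under the assumptions of Proposition~\ref{main_prp}, there exist $m\ge1$, a symplectic manifold~$Y$ over~$B$, and two chains of the same type in~$Y$ whose ends are isomorphic over~$B$ to
$$X_0\sqcup(m-1)X_0\qquad\hbox{and}\qquad X_1\sqcup(m-1)X_0.$$
\end{prp}

Here $(m-1)X_0$ is the disjoint union of $m-1$ copies of~$X_0$. We prove this proposition in Sections~\ref{frame_subs} and~\ref{flag_subs} and deduce the results of Section~\ref{main_sec} in Section~\ref{pf_subs}.

\subsection{Framed embeddings}\label{frame_subs}

\begin{lmm}\label{frame_lmm}
There exist $c\ge2$, a symplectic $2(n+c)$-manifold~$N$ over~$B$, a smooth map
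$$\phi\colon N\lra S^{2c}=\C^c\cup\{\infty\},$$
and disjoint open balls $U_0,U_1\subset\C^c$ such that $\phi^{-1}(U_i)$ is the symplectic product $X_i\times U_i$, the map~$\phi$ restricts to the projection on it, and the induced map $X_i\to B$ is homotopic to~$f_i$.
\end{lmm}

\begin{proof}
Let $f\colon Z\to B$ be a stably complex cobordism from $X_0$ to~$X_1$. Choose a map $\kappa\colon Z\to\Gr$ to a complex Grassmannian so that the pullback of the tautological bundle~$\xi$ represents the stable complex tangent bundle of~$Z$. Fix symplectic forms $\om_B$ and~$\om_{\Gr}$. We can write
$$f^*a-f^*[\om_B]-\kappa^*[\om_{\Gr}]=\sum_{j=1}^p\la_jb_j\in H^2(Z;\R)$$
with $\la_j>0$ and $b_j$ integral. For large~$d$, each $b_j$ is the pullback of the hyperplane class by a map $Z\to\P^d$. Let
$$N_0=B\times\Gr\times(\P^d)^p,$$
with the product form in which the lines of the $j$-th projective space have area~$\la_j$. The above maps define $u\colon Z\to N_0$ with $u^*[\om_{N_0}]=f^*a$.

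Choose a complex vector bundle~$G$ over~$N_0$ of large rank so that $TN_0\oplus G$ is the direct sum of~$\xi$ and a trivial bundle. Let $N=\P(G\oplus\C)$, with a coupling form whose fibers are small. We normalize this form so that the section $\P(0\oplus\C)$ is a symplectic copy of~$N_0$; its normal bundle is~$G$. We view $u$ as a map to~$N$ and define $c$ by $\dim N=2(n+c)$. We can assume that $c\ge n+2$. By the choice of~$G$, there is an isomorphism
$$\Phi\colon u^*TN\lra TZ\oplus\R^{2c-1}$$
that restricts over~$X_i$ to an isomorphism of symplectic vector bundles $u^*TN\to TX_i\oplus\C^c$. The first real axis of~$\C^c$ corresponds to the collar direction of~$Z$, oriented from $X_0$ to~$X_1$.

We now use Gromov's theorem; see \cite[Section~3.4.2]{Gr} or \cite[Theorem~12.1.1]{EM}. It concerns an embedding of codimension at least~4 of a closed symplectic manifold into another. Suppose this embedding preserves the symplectic class and its differential is homotopic through monomorphisms to a symplectic monomorphism. The embedding is then isotopic to a symplectic one, whose differential is homotopic to the given symplectic monomorphism through symplectic monomorphisms.

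Since $c\ge n+2$, the restriction of~$u$ to $X_0\sqcup X_1$ can be perturbed to an embedding, and any two monomorphisms covering it are homotopic. Furthermore, $u^*[\om_N]|_{X_i}=f_i^*a=[\om_i]$. After homotoping $u$ and~$\Phi$, we can thus assume that $u$ embeds $X_0\sqcup X_1$ symplectically and that $\Phi|_{X_i}$ is induced by $du$ and a symplectic trivialization of the normal bundle. This trivialization extends to a product symplectic neighborhood of~$X_i$.

By general position, we can further assume that $u$ embeds~$Z$ and that the collars of~$Z$ run along the first real axis in these neighborhoods. The remaining coordinates frame the normal bundle of~$Z$ over the collars. The isomorphism~$\Phi$ extends this framing stably over~$Z$. Since the rank $2c-1$ exceeds $\dim Z+1$, the framing itself extends.

Let $Z^+\subset N$ be the union of~$Z$ with short open exterior collars. It has a tubular neighborhood $Z^+\times\R^{2c-1}$ that agrees with the product coordinates near $X_0$ and~$X_1$. Choose a proper function $t\colon Z^+\to\R$ such that $t^{-1}(i)=X_i$ and $t-i$ is the collar coordinate near~$X_i$. Define $\phi(x,y)=(t(x),y)$ on the tubular neighborhood and $\phi=\infty$ elsewhere, and smooth this map near $\phi^{-1}(\infty)$. Small balls around $(0,0)$ and $(1,0)$ in $\R\times\R^{2c-1}=\C^c$ are as required.
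\end{proof}

\subsection{Construction of chains}\label{flag_subs}

Let $m=(c-1)!$. By Bott's theorem~\cite{Bo}, there is a complex vector bundle of rank~$c$ over~$S^{2c}$ with Euler number~$m$. We give it a Hermitian metric and a connection that are trivialized over $U_0$ and~$U_1$, after shrinking these balls. Given any $m$ distinct points~$p$ of $U_0\cup U_1$, there is a section that vanishes only at these points and equals $v\mapsto v-p$ near each of them. Indeed, the only obstruction to extending these germs without zeros is the difference between the Euler number and~$m$.

We make two choices: all $m$ points in~$U_0$, or one point in~$U_1$ and the others in~$U_0$. Pulling back by~$\phi$, we obtain a rank~$c$ bundle $Q\to N$ with two sections. Their zero sets are the two manifolds in Proposition~\ref{constr_prp}.

Let $Y\to N$ be the bundle of complete flags
$$0=Q_0\subset Q_1\subset\ldots\subset Q_c=Q.$$
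We give it the symplectic form $\om_N+\epsilon\,\Omega$, where $\Omega$ is the coupling form of an invariant K\"ahler form on the flag manifold $\Fl(\C^c)$ and $\epsilon>0$ is small. For either of the two sections~$\sigma$, define
$$Y^j=\{\sigma\in Q_{c-j}\}\subset Y,\qquad j=0,\ldots,c.$$
For $j\ge1$, $Y^j$ is the zero set in~$Y^{j-1}$ of the section of $A_j=Q_{c-j+1}/Q_{c-j}$ induced by~$\sigma$. We verify that this is a chain.

Near a copy $X_i\times\{p\}$ in $\sigma^{-1}(0)$, the space~$Y$ is the symplectic product of~$X_i$ and an open subset of the K\"ahler manifold $\C^c\times\Fl(\C^c)$. The subspace~$Y^j$ is the product of~$X_i$ and the complex submanifold $\{v-p\in Q_{c-j}\}$. The latter is cut out transversely and holomorphically in its predecessor. The conditions on a chain thus hold here for every $\epsilon>0$.

Over the complement of a smaller neighborhood of $\sigma^{-1}(0)$, the space~$Y^c$ is empty. Each $Y^j$ with $j<c$ is a fiber bundle over this compact region, and its fibers are complex submanifolds of the flag manifold. By Thurston's argument \cite[Chapter~6]{MS}, $Y^j$ is symplectic there for small~$\epsilon$, and its orientation is the product of those of the base and the fiber. The defining sections are holomorphic and transverse to zero along the fibers. They thus preserve the normal orientations.

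The end of this chain is $\sigma^{-1}(0)\times\Fl(\C^c)$. We prolong it by a fixed chain of smooth complex hypersurfaces in the second factor. First impose $Q_1\subset\C^{c-1}$, then $Q_1\subset\C^{c-2}$, and so on until $Q_1=\C^1$. Next impose $Q_2\subset\C^{c-1}$, and so on until $Q_2=\C^2$, and continue in this way until the flag is standard. Each condition on~$Q_j$ is the transverse vanishing of a section of $(Q_j/Q_{j-1})^*$. These line bundles are defined on all of~$Y$ and do not depend on~$\sigma$. The two resulting chains thus have the same type, and their ends are the two zero sets $\sigma^{-1}(0)$. This completes the proof of Proposition~\ref{constr_prp}.

\subsection{Proofs of the main statements}\label{pf_subs}

\begin{proof}[{\bf\emph{Proof of Proposition~\ref{main_prp}}}]
If $n=0$, the manifolds $X_0$ and~$X_1$ have the same number of points over each component of~$B$ and so are isomorphic. Suppose the claim holds in all dimensions less than~$2n$, for all~$B$. By Proposition~\ref{chain_prp}, the ends of the chains provided by Proposition~\ref{constr_prp} are equal in~$\cS_n(Y)$. Composing with $Y\to B$, we obtain
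$$[X_0]+(m-1)[X_0]=[X_1]+(m-1)[X_0]\in\cS_n(B).$$
Thus, $[X_0]=[X_1]$.
\end{proof}

\begin{proof}[{\bf\emph{Proof of Theorem~\ref{main_thm}}}]
Every element of~$\cS_n$ is of the form $[X_0]-[X_1]$. Suppose $\chi(X_0)=\chi(X_1)$. Choose real numbers $\la_1,\ldots,\la_p$, linearly independent over~$\Q$, and line bundles~$L_{i,j}$ over~$X_i$ so that
$$[\om_i]=\sum_{j=1}^p\la_jc_1(L_{i,j}),\qquad i=0,1.$$
The monomials in the~$\la_j$ are linearly independent in $\Sym^*\R$. Thus, the two tuples $(X_i,L_{i,1},\ldots,L_{i,p})$ have the same mixed Chern numbers. The line bundles are classified by maps to $B=(\P^d)^p$ with $d$ large. The group $MU_{2n}(B)$ is torsion-free, and so its elements are determined by these numbers~\cite{St}. Proposition~\ref{main_prp} applies, with $a$ the combination of the hyperplane classes with the coefficients~$\la_j$. We conclude that $[X_0]=[X_1]$, and so $\chi$ is injective.

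By Example~\ref{surf_eg}, the image of~$\chi$ contains $\Sym^*\R$. The group~$MU_*$ is generated by projective manifolds~\cite{St}. For every $x\in MU_{2n}$, the image therefore contains an element of the form
$$x+x_1+\ldots+x_n,\qquad x_j\in MU_{2n-2j}\otimes\Sym^j\R.$$
Since the image is a subring, it contains $MU_{2n}\otimes\Sym^*\R$ by induction on~$n$. Thus, $\chi$ is surjective.

The kernel of the homomorphism $\cS_*\to MU_*$ corresponds under~$\chi$ to the ideal generated by $\Sym^1\R$. It is thus generated by the differences $[\P^1(\la)]-[\P^1(\la')]$, which vanish in~$\cD_*$. Since the Chern numbers are deformation invariants, $\cD_*\to MU_*$ is well-defined and bijective.
\end{proof}

\begin{proof}[{\bf\emph{Proof of Corollary~\ref{val_crl}}}]
By~\cite{SU}, the ring~$MU_*$ is generated by smooth projective toric varieties. The surjectivity argument above then uses only toric manifolds, which gives~(1). Claim~(2) restates $\cD_*\cong MU_*$.

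Let $\nu$ be an invariant as in~(3). The group~$\cS_n$ is generated by the products $\tilde x\,\la_1\cdots\la_j$, where $\tilde x$ runs over fixed lifts of a basis of~$MU_{2n-2j}$ and $\la_1,\ldots,\la_j\in\R$ are the differences of spheres in Example~\ref{surf_eg}. The value of~$\nu$ on such a product is additive and continuous in each~$\la_i$, and so is $\R$-linear in each. The dimension of the space of these invariants is therefore at most the sum of the ranks of the groups~$MU_{2n-2j}$. This sum is the number of the monomials~$c_I\om^j$. Their integrals are linearly independent, because $\chi$ is surjective.
\end{proof}

\begin{proof}[{\bf\emph{Proof of Corollary~\ref{nc_crl}}}]
By \cite[Lemma~5.2]{TMZ} and its proof, the disk can be oriented so that $d\pi$ preserves the symplectic normal orientations of all fibers away from the~$X_{ij}$. Thus, $[\cZ_{\la}]=\sum_i[X_i]$ in $H_{2n}(\cZ;\Z)$. The restriction of~$T\cZ$ to~$\cZ_{\la}$ is $T\cZ_{\la}\oplus\C$. By \cite[Proposition~5.1]{TMZ}, $\bigotimes_i\cO_{\cZ}(X_i)$ is trivial. The restriction of~$T\cZ$ to~$X_i$ is therefore the bundle classified by~$\tau_i$. The formula follows by evaluating the classes $c_I(T\cZ)[\om_{\cZ}]^j$ on the two cycles. The last claim then follows from Theorem~\ref{main_thm}.
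\end{proof}

\appendix

\section{Transversality with weights}\label{trans_app}

We deduce Proposition~\ref{trans_prp} from the following perturbation statement. Its proof is that of Donaldson and Auroux \cite{Do,Au1}, with the peak sections rescaled.

\begin{lmm}\label{pert_lmm}
Let $J_t$, $w_{j,t}$, and~$s_t$ with $t\in[0,1]$ be continuous families of suitable structures, weights, and asymptotically holomorphic tuples, with constants independent of~$t$. For every $\de>0$ and all large~$k$, there is a continuous family~$s_t'$ of asymptotically holomorphic and uniformly transverse tuples such that
$$|s'_{j,t}-s_{j,t}|+|\na(s'_{j,t}-s_{j,t})|\le\de\,w_{j,t}\,.$$
\end{lmm}

\begin{proof}
We use the following local result; see \cite{Au3}, as well as \cite[Proposition~2]{Au2} for $m>d$. There is an integer $p=p(d,m)$ with the following property. Let $\de\in(0,1/4)$ and $\eta=\de(\log\de^{-1})^{-p}$. Suppose $\varphi_t$ is a continuous path of maps from the ball of radius~$11/10$ in~$\C^d$ to~$\C^m$ with $|\varphi_t|\le1$ and $\|\dbar\varphi_t\|_{C^1}\le\eta$. There is then a continuous path of complex affine maps~$\ell_t$, with coefficients of size at most~$\de$, such that $\varphi_t-\ell_t$ is $\eta$-transverse to zero on the unit ball.

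For each $x\in Y$, the construction of \cite{Do,Au1} provides approximately holomorphic coordinates~$\zeta$ centered at~$x$ and peak sections $\sigma_{j,x}$ of $E_j\otimes L^k$. They depend continuously on~$t$, which we omit from the notation. The norm of~$\sigma_{j,x}$ is bounded below on $\{|\zeta|\le11/10\}$. The sections $\sigma_{j,x}$ and $\zeta_i\sigma_{j,x}$ satisfy the unweighted bounds for asymptotically holomorphic sections with an additional factor of $e^{-\kappa d_k(x,\cdot)^2}$, for some $\kappa>0$.

By~\eqref{weight_e}, $w_j$ is comparable to the constant $w_j(x)$ on this ball. The map with the components
$$s_j\big/\big(w_j(x)\sigma_{j,x}\big)$$
is therefore bounded, and its $\dbar$-derivative is $O(k^{-1/2})$ in~$C^1$. We apply the local result to a fixed multiple of this map. It shows that subtracting $w_j(x)\ell_j(\zeta)\sigma_{j,x}$ from~$s_j$, with suitable $\ell_j=O(\de)$, makes $s$ transverse on the unit ball in the weighted sense, with a constant comparable to $\de(\log\de^{-1})^{-p}$. By~\eqref{weight_e} again,
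$$w_j(x)e^{-\kappa d_k(x,y)^2}\le C'w_j(y)e^{-\kappa d_k(x,y)^2/2}\qquad\forall~y\in Y.$$
Relative to the weights, this correction thus has size $O(\de)$ and Gaussian decay. Weighted transversality is stable under perturbations that are small in the weighted $C^1$-norm.

These are the only inputs for the globalization in~\cite{Do}. Cover $Y$ by unit balls whose centers fall into $O(R^{\dim Y})$ classes, each consisting of points at mutual distances at least~$R$. Perturb simultaneously at all centers of the $i$-th class, with a size~$\de_i$. Here $\de_1$ is a small multiple of the given~$\de$, and $\de_{i+1}$ is a small fixed multiple of $\de_i(\log\de_i^{-1})^{-p}$. The later perturbations then do not destroy the transversality already achieved. The perturbations within one class interfere by $O(\de_ie^{-\kappa R^2/4})$. Since $\log\de_i^{-1}$ is bounded by a polynomial in~$R$, this is negligible compared to $\de_i(\log\de_i^{-1})^{-p}$ for a large~$R$ independent of~$k$.
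\end{proof}

\begin{proof}[{\bf\emph{Proof of Proposition~\ref{trans_prp}}}]
For~(1), start with the zero tuple. Apply Lemma~\ref{pert_lmm} to each subtuple in turn, each time with~$\de$ so small that the earlier conditions persist. The restrictions to~$D$ are treated by the same argument with the centers and the balls in~$D$. This is possible because $D$ is $J$-complex: the coordinates at $x\in D$ can be adapted to~$T_xD$, and the peak sections of~$Y$ then restrict to peak sections of~$D$.

For~(2), form a path of asymptotically holomorphic tuples in three stages. First scale $s^0$ to zero. Then keep the tuple zero, move $J_0$ to~$J_1$, and change the weights through $(w_j^0)^{1-t}(w_j^1)^t$. Finally, scale zero to~$s^1$. Apply Lemma~\ref{pert_lmm} to this path, with $\de$ much smaller than the transversality constants of $s^0$ and~$s^1$. The straight segments from the endpoints of the perturbed path to $s^0$ and~$s^1$ consist of asymptotically holomorphic and uniformly transverse tuples. The zero sets along the combined path provide the required isotopy.
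\end{proof}

\end{document}
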